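\documentclass{amsart}

\usepackage{amsmath,amsthm,amssymb,mathrsfs,enumitem,hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\Shv}{\operatorname{Shv}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Top}{\mathrm{Top}}
\newcommand{\pt}{\mathrm{pt}}

\title{Closed manifolds with the same sheaves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\begin{abstract}
We show that a closed manifold cannot be recovered from its derived category of sheaves, over any field.
For $n\geq 28$ and every $r$, we construct $r$ pairwise non-homeomorphic closed simply connected smooth $n$-manifolds whose $\infty$-categories of $\mathcal C$-valued sheaves are equivalent, for every presentable stable $\infty$-category $\mathcal C$ on which some prime acts invertibly.
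When $2$ acts invertibly, $S^{10}\times S^{n-10}$ shares its category of sheaves with a non-smoothable manifold.
The equivalences are assembled from Radon transforms on $\mathrm{CAT}(0)$ homology manifolds.
\end{abstract}

\maketitle

This note is about how much of a space $X$ is encoded in the $\infty$-category $\Shv(X,\mathcal C)$ of sheaves with values in a stable $\infty$-category $\mathcal C$. Extending a result of Neeman \cite{neeman}, Harr \cite{harr-compact} showed that the compact objects of this category are locally constant. For a finite complex they therefore depend only on the homotopy type, and by Efimov \cite{efimov} so do the finitary localizing invariants. At the other extreme, Aoki \cite{aoki} showed that the derived category of sheaves over a field, \emph{together with its tensor product}, determines any sober space.

Between these lies the reconstruction problem for the category alone. Call $X$ and $Y$ \emph{$\mathcal C$-partners} if $\Shv(X,\mathcal C)\simeq\Shv(Y,\mathcal C)$, in analogy with Fourier--Mukai partners in algebraic geometry. Harr \cite{harr-reconstruction} recently proved that graphs, surfaces of finite type and the $3$-sphere have no non-homeomorphic $\mathcal D(\Z)$-partners among locally compact triangulable spaces, and asked whether any two non-homeomorphic triangulable spaces are $\mathcal D(\Z)$-partners. We take up the following two questions:
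\begin{enumerate}[label=(\arabic*)]
\item Is a closed manifold determined, among closed manifolds, by its category of sheaves?
\item Which modifications of a space leave its category of sheaves unchanged?
\end{enumerate}

We answer question (1) in the negative whenever some prime acts invertibly on $\mathcal C$. This includes the derived category of any field or local ring, and the $\infty$-category of $p$-local spectra. In each dimension $n\geq28$ there are arbitrarily large finite families of closed simply connected smooth manifolds which are pairwise non-homeomorphic, and which are $\mathcal C$-partners for all such $\mathcal C$ at once (Theorem~\ref{thm:main}). If $2$ acts invertibly, then even a product of two spheres has a partner which is a closed manifold without any smooth structure (Theorem~\ref{thm:kervaire}). Our method needs to invert a prime. We do not know whether non-homeomorphic closed manifolds can be partners for $\mathcal C=\mathcal D(\Z)$ or $\mathcal C=\mathrm{Sp}$.

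Toward question (2), we show that in a $\Z[1/p]$-homology manifold any collapsible subpolyhedron can be crushed to a point without changing the category of sheaves, provided $p$ is inverted in the coefficients (Theorem~\ref{thm:collapse}). The equivalence is built from Radon transforms along horoballs. We then construct a singular $\Z[1/p]$-homology manifold with two collapsible subpolyhedra whose quotients are different smooth manifolds. The source of the difference is that an even lattice of determinant $p^2$ can have signature $4$, whereas the signature of an even unimodular lattice is divisible by $8$.

Our inversion formula is modelled on Schapira's for constructible functions \cite{schapira}, on Gao's Radon transform for sheaves on $\R^n$ \cite{gao}, and on the metric kernels of Petit and Schapira \cite{petit-schapira}. The use of nonpositively curved metrics on singular homology manifolds is inspired by \cite{davis-januszkiewicz,ancel-guilbault}. That surgery invariants change on passing to homology manifolds over subrings of $\Q$ is classical, see \cite{quinn,anderson}; we carry out by hand the cases we need.

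\subsection*{Notation and conventions}
We use $\infty$-categories as in \cite{HTT,HA} and the six operations for sheaves as in \cite{volpe}. All spaces on which we take sheaves are locally compact, separable metrizable and finite-dimensional, so equivalences of sheaves can be checked on stalks \cite[\S~7.2]{HTT}.

Fix a subring $k\subseteq\Q$. We write $\Shv_k(X)$ for sheaves of $k$-local spectra, $\one$ for the unit, and $\one_A$ for the constant sheaf on a locally closed subset $A$, extended by zero. If $\mathcal C$ is presentable and stable, and every prime invertible in $k$ acts invertibly on $\mathcal C$, then $\Shv(X,\mathcal C)\simeq\Shv_k(X)\otimes\mathcal C$. It therefore suffices to construct equivalences for $\Shv_k$.

We abbreviate $\Gamma(A)=\Gamma(A,\one)$ and $\Gamma_c(A)=\Gamma_c(A,\one)$, and call a compact space $A$ \emph{acyclic} if $\one\to\Gamma(A)$ is an equivalence. The spectrum $\Gamma_c(A)$ is bounded below, and its homology is the compactly supported cohomology of $A$ with coefficients in $k$. So equivalences between such spectra can be checked in cohomology.

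A \emph{kernel} $\mathscr K\in\Shv_k(X\times Y)$ defines the functor $p_{2!}(\mathscr K\otimes p_1^*{-})$ from $\Shv_k(X)$ to $\Shv_k(Y)$. Kernels of composites are computed by proper base change.

\section{$k$-homology manifolds}

\begin{defn}
A \emph{$k$-homology $n$-manifold} is a locally compact polyhedron $X$ such that $H_*(X,X\setminus x;k)$ is a copy of $k$ in degree $n$ for every $x\in X$. If $X$ is compact and has the $k$-homology of $S^n$, it is a \emph{$k$-homology sphere}.
\end{defn}

Links in a $k$-homology manifold are $k$-homology spheres, and the open cone on a $k$-homology sphere is a $k$-homology manifold. The dualizing complex $\omega_X$ with coefficients in $k$ is locally equivalent to $k[n]$, and Poincar\'e duality holds \cite[Ch.~V]{bredon}.

\begin{lem}\label{lem:duality}
\begin{enumerate}[label=(\arabic*)]
\item If $X$ is a contractible $k$-homology $n$-manifold and $U\subseteq X$ is open and weakly contractible, then $\Gamma_c(U)\xrightarrow{\sim}\Gamma_c(X)\simeq\one[-n]$.
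\item Let $\pi\colon X\to Y$ be a proper map of polyhedra with contractible fibers. If $X$ is a $k$-homology $n$-manifold, then so is $Y$.
\item Let $\pi\colon X\to M$ be a map with contractible fibers from a compact polyhedron to a closed orientable $n$-manifold, which is a homeomorphism over some nonempty open set. If $X\setminus c$ is a connected $k$-homology $n$-manifold for some $c\in X$, then $X$ is a $k$-homology manifold.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is Poincar\'e duality. In (2), dualizing $k_Y\simeq\pi_*k_X$ gives $\pi_*\omega_X\simeq\omega_Y$. The stalk of $\omega_Y$ at $y$ is thus $\Gamma(\pi^{-1}(y),\omega_X)\simeq k[n]$.

In (3), we likewise have $\pi_*\omega_X\simeq\omega_M\simeq k_M[n]$, whence a map $k_X[n]\to\omega_X$. On $X\setminus c$ this is a section of a local system of rank one. It generates at some point, and hence at every point. So the cofiber of the map is supported at $c$. It is also killed by $\pi_*$, and therefore vanishes.
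\end{proof}

\section{When is the Radon transform invertible?}\label{sec:radon}

In this section $X$ is a $k$-homology $n$-manifold with a proper $\mathrm{CAT}(0)$ metric, whose ideal boundary $Z$ is finite-dimensional. We recall some facts from \cite[Ch.~II.8]{BH}. The space $\overline X=X\cup Z$ is compact, and it contracts along geodesics onto any point of $X$. For a base point $o$, the Busemann function
$$
b(x,z)=b_z(x)=\lim_{w\to z}\big(d(x,w)-d(o,w)\big)
$$
is continuous on $X\times Z$, and is convex and $1$-Lipschitz in $x$. If $\varphi^z_s(x)$ is the point at distance $s$ along the ray from $x$ to $z$, then $b_z(\varphi_s^zx)=b_z(x)-s$. Nothing in this section changes if a constant is added to $b$.

Let $\widehat Z=(Z\times\R)\cup\{\infty\}$ be the open cone on $Z$ with vertex at $t=+\infty$. To a point $a=(z,t)$ we attach the horoballs
$$
H_a=\{b_z\leq t\},\qquad H_a^\circ=\{b_z<t\},
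$$
and we put $H_\infty=H^\circ_\infty=X$.

\begin{lem}\label{lem:convex}
\begin{enumerate}[label=(\arabic*)]
\item If $z\neq z'$, then $b_z-b_{z'}$ tends to $+\infty$ along every ray to $z'$.
\item If $|c|<d(x,y)$, then $\{z\in Z\mid b_z(x)+c\leq b_z(y)\}$ is acyclic.
\item Let $a=(z,t)$. Then $\Gamma_c(H_a)\simeq0$ and $\Gamma_c(H_a^\circ)\xrightarrow{\sim}\Gamma_c(X)$. If $a'=(z',t')$ with $z\neq z'$, then $\Gamma_c(H_a\cap H^\circ_{a'})\simeq0$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Along the ray $\varphi_s^{z'}(x)$ the difference is convex and nondecreasing, so it either tends to $+\infty$ or is constant. In the second case $\varphi^{z'}_s(x)$ and $\varphi^z_s(x)$ are both nearest points to $x$ in the closed convex set $\{b_z\leq b_z(x)-s\}$. They then agree for all $s$, and $z=z'$.

(2) The function $\beta(w)=d(w,y)-d(w,x)$ extends continuously to $\overline X$ by $\beta(z)=b_z(y)-b_z(x)$. By the triangle inequality, $\beta$ does not decrease as $w$ moves toward $x$, and does not increase as $w$ moves toward $y$. Hence the compact set $F=\{\beta\geq c\}\subseteq\overline X$ contracts onto $x$, and the open set $X\setminus F$ contracts onto $y$. Lemma~\ref{lem:duality}(1) gives $\Gamma_c(F\cap X)\simeq0$. Thus $\Gamma(F\cap Z)\simeq\Gamma(F)\simeq\one$.

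(3) We make two observations. First, let $F\subseteq H_a$ be closed and invariant under $\varphi^z$. The flow $F\times[0,\infty)\to F$ is proper: if $\varphi^z_s(x)$ lies in a given compact set, then $s\leq t-b_z(\varphi_s^zx)$ is bounded, and hence so is $x$. The identity of $\Gamma_c(F)$ therefore factors through $\Gamma_c(F\times[0,\infty))\simeq0$, so $\Gamma_c(F)\simeq0$.

Second, let $U\subseteq X$ be open and invariant under the flow toward some ideal point, and suppose every orbit enters $U$. Then every compact set flows into $U$. So $U$ is weakly contractible, and $\Gamma_c(U)\xrightarrow{\sim}\Gamma_c(X)$.

These observations give the first two claims. For the third, put $u=b_z-t$ and $v=b_{z'}-t'$. The set $\{u\leq0,\ v<0\}$ is the disjoint union of the relatively open and closed subsets
$$
\{u\leq0\}\setminus\{u\leq0,\ u\leq v\}
\qquad\text{and}\qquad
\{v<0\}\setminus\{v<0,\ v<u\}.
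$$
The first observation applies to both sets in the first difference, since $u-v$ does not increase along $\varphi^z$. By (1), the second observation applies to both sets in the second difference. So both differences have vanishing $\Gamma_c$.
\end{proof}

For a continuous function $h\colon X\times Z\to\R$, let $\Phi_h\colon\Shv_k(X)\to\Shv_k(\widehat Z)$ have kernel $\one_{I(h)}$, where $I(h)$ is the closed set
$$
I(h)=\{(x,(z,t))\mid h(x,z)\leq t\}\cup\big(X\times\{\infty\}\big).
$$
If $h\leq h'$, restriction gives a natural transformation $\Phi_h\to\Phi_{h'}$. The \emph{Radon transform} is $\Phi=\Phi_b$. In the other direction, let $\Psi\colon\Shv_k(\widehat Z)\to\Shv_k(X)$ have kernel $\one_{I^\circ}[n]$, where $I^\circ$ is the open set $\{(a,x)\mid x\in H_a^\circ\}$.

Finally, for $c\geq0$ let $P_c$ be the endofunctor of $\Shv_k(\widehat Z)$ with kernel $\one_{J_c}$, where
$$
J_c=\{((z,t),(z,t'))\mid t+c\leq t'\}\cup\big(\widehat Z\times\{\infty\}\big).
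$$
It depends only on the space $Z$. The fiber product of $I(h)$ and $J_c$ over $\widehat Z$ maps properly onto $I(h+c)$, and the fibers are compact intervals or cones. Hence
\begin{equation}\label{eq:shift}
P_c\Phi_h\simeq\Phi_{h+c},
\end{equation}
compatibly with the restriction maps $P_0\to P_c$ and $\Phi_h\to\Phi_{h+c}$.

\begin{thm}\label{thm:radon}
There are equivalences $\Psi\Phi\simeq\mathrm{id}$ and $\Phi\Psi\simeq P_0$.
\end{thm}
\begin{proof}
For continuous $f,g\colon Z\to\R$, consider the set $\{f(z)\leq t,\ g(z)<t\}\cup\{\infty\}$ in $\widehat Z$. Its part over $\{f>g\}$ is fibered by half-open intervals, and the rest is an open cone on $\{f\leq g\}$. Its compactly supported cohomology is therefore $\fib(\one\to\Gamma(\{f\leq g\}))$. It follows that the kernel of $\Psi\Phi_{b+c}$ has stalk
\begin{equation}\label{eq:stalk}
\fib\Big(\one\to\Gamma\big(\{z\mid b_z(x)+c\leq b_z(y)\}\big)\Big)[n]
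\end{equation}
at $(x,y)$. By Lemma~\ref{lem:convex}(2), this vanishes if $d(x,y)>|c|$.

In particular, the kernel of $\Psi\Phi$ is supported on the diagonal. There it is the compactly supported pushforward of $\one[n]$ along $I^\circ\to X$. The substitution $t\mapsto t-b_z(x)$ makes this map a trivial bundle with fiber the open cone on $Z$. Since $\overline X$ is contractible, $\fib(\one\to\Gamma(Z))\simeq\Gamma_c(X)\simeq\one[-n]$. So the kernel is the constant sheaf on the diagonal.

The kernel of $\Phi\Psi$ has stalk $\Gamma_c(H_a^\circ\cap H_{a'})[n]$ at $(a,a')$. If $(a,a')\notin J_0$, then either the intersection is a closed horoball or the two horoballs have different centers. The stalk then vanishes by Lemma~\ref{lem:convex}(3). If $(a,a')\in J_0$, the intersection is $H_a^\circ$. The inclusions $H_a^\circ\subseteq X$ then identify the restriction of the kernel to $J_0$ with the constant sheaf at $\Gamma_c(X)[n]\simeq\one$.
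\end{proof}

\begin{cor}\label{cor:boundary}
Let $X'$ be a second such space with the same ideal boundary $Z$, and let $\Phi',\Psi'$ be its transforms. Then $\Psi'\Phi\colon\Shv_k(X)\to\Shv_k(X')$ is an equivalence.
\end{cor}
\begin{proof}
We have $(\Psi\Phi')(\Psi'\Phi)\simeq\Psi P_0\Phi\simeq\Psi\Phi\Psi\Phi\simeq\mathrm{id}$, and symmetrically.
\end{proof}

\section{When can a subspace be collapsed?}

To use Corollary~\ref{cor:boundary} inside a larger space, we need equivalences that can be glued.

\begin{defn}\label{defn:rel}
Let $W$ and $W'$ be compact spaces containing $Z$ as a closed subspace. We write $W\sim_ZW'$ if the diagrams of pullback functors
$$
\Shv_k(\pt)\to\Shv_k(W)\to\Shv_k(Z),\qquad
\Shv_k(\pt)\to\Shv_k(W')\to\Shv_k(Z)
$$
are equivalent as factorizations of $\Shv_k(\pt)\to\Shv_k(Z)$.
\end{defn}

The relation persists if $Z$ is replaced by a closed subspace. By Corollary~\ref{cor:glue}, it is also preserved by gluing along $Z$ and by suspension.

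\begin{lem}\label{lem:rough}
Let $X$ and $X'$ be $k$-homology $n$-manifolds with proper $\mathrm{CAT}(0)$ metrics, and suppose the ideal boundary $Z$ of $X'$ is finite-dimensional. Let $\pi\colon X\to X'$ be a map with contractible fibers such that $|d(\pi x,\pi y)-d(x,y)|\leq C$ for some constant $C$. Then $\pi$ extends to a map $\overline\pi\colon\overline X\to\overline X{}'$ which is a homeomorphism on ideal boundaries, and $\overline X\sim_Z\overline X{}'$.
\end{lem}
\begin{proof}
`The boundary.' Use $\pi(o)$ as the base point of $X'$. If $w_j\in X$ converges to an ideal point $z$, then every limit point $z'$ of $\pi(w_j)$ is ideal and satisfies $|b'_{z'}\pi-b_z|\leq2C$. By Lemma~\ref{lem:convex}(1) and the surjectivity of $\pi$, this inequality determines each of $z,z'$ in terms of the other. So $\pi$ extends continuously, and the extension is a homeomorphism on boundaries. We use it to identify them.

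Add $2C$ to $b$ and put $c=4C$, so that $b'\pi\leq b\leq b'\pi+c$. We obtain natural transformations
\begin{equation}\label{eq:six}
\Phi_{b'\pi}\to\Phi_b\to\Phi_{b'\pi+c}\to\Phi_{b+c}.
\end{equation}
Since $\Phi_{b'\pi}\simeq\Phi'\pi_*$, applying $\Psi'$ to the first gives
$$
\alpha\colon\pi_*\to\Theta=\Psi'\Phi_b,
$$
and $\Theta$ is an equivalence by Corollary~\ref{cor:boundary}. By Lemma~\ref{lem:convex}(3), both $\Phi_{b'\pi}(\one)$ and $\Phi_b(\one)$ are supported at $\infty$, where the map between them is the identity of $\Gamma_c(X)$. So $\alpha$ is an equivalence on the constant sheaf.

`Germs at infinity.' Let $G=i^*j_*$, where $j\colon X'\to\overline X{}'$ and $i\colon Z\to\overline X{}'$ are the inclusions. We claim that $G\alpha$ is an equivalence.

Let $\mathscr N$ be the kernel of the cofiber of $\Psi'\Phi_{b'}\to\Psi'\Phi_{b'+c}$. By \eqref{eq:stalk}, it is supported on $S=\{(x,y)\mid d(x,y)\leq c\}$. Moreover $p_{1!}\mathscr N\simeq0$. Indeed, integrating over $y$ first, using $\Gamma_c(H_a^\circ)\simeq\Gamma_c(X')$, identifies its stalk at $x$ with the cofiber of the restriction map between the cohomologies of two compact cones in $\widehat Z$.

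The union of $S$ and the diagonal of $Z$ is closed in $\overline X{}'\times\overline X{}'$. Both of its projections to $\overline X{}'$ are homeomorphisms over $Z$. Proper base change therefore gives $Gp_{2*}\simeq Gp_{1*}$ on sheaves on $S$. For every sheaf $\mathscr F$ on $X'$ we get
$$
Gp_{2*}(\mathscr N\otimes p_1^*\mathscr F)\simeq G(p_{1*}\mathscr N\otimes\mathscr F)\simeq0.
$$
By \eqref{eq:shift}, this says that $G\Psi'$ inverts $P_0\to P_c$ on the essential image of $\Phi'$.

Both $\Phi_{b'\pi}$ and $\Phi_b\simeq P_0\Phi_b\simeq\Phi'\Psi'\Phi_b$ take values in that image. Using \eqref{eq:shift} again, $G\Psi'$ inverts both twofold composites in \eqref{eq:six}. It therefore inverts all three maps, which proves the claim.

`Gluing.' By recollement \cite[\S~A.8]{HA}, a sheaf on $\overline X{}'$ is a triple consisting of a sheaf $\mathscr F'$ on $X'$, a sheaf $\mathscr E$ on $Z$, and a map $\mathscr E\to G\mathscr F'$. The same holds for $\overline X$, with gluing functor $G\pi_*$ by proper base change. The formula
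$$
\overline\Theta(\mathscr F,\mathscr E,\phi)=(\Theta\mathscr F,\mathscr E,G\alpha\circ\phi)
$$
thus defines an equivalence $\Shv_k(\overline X)\to\Shv_k(\overline X{}')$. The transformation $\alpha$ extends to $\overline\pi_*\to\overline\Theta$, which is invertible on the constant sheaf and after restriction to $Z$. The functor $\overline\pi_*$ is a morphism between the factorizations of Definition~\ref{defn:rel}, by the unit and base change equivalences. Hence so is $\overline\Theta$.
\end{proof}

\begin{lem}\label{lem:arc}
Let $Z$ be a finite flag complex which is the union of full subcomplexes $A_0$ and $A_1$, and put $B=A_0\cap A_1$. Form the union of joins
$$
W=(c_0*A_0)\cup(B*[c_0,c_1])\cup(c_1*A_1).
$$
If $W\setminus Z$ is a $k$-homology manifold, then $W\sim_Z\Cone(Z)$.
\end{lem}
\begin{proof}
Let $X'$ be the union of the Euclidean orthants $[0,\infty)^\sigma$ for $\sigma\in Z$, with the path metric. As $Z$ is flag, $X'$ is $\mathrm{CAT}(0)$ \cite[II.5.18, II.3.14]{BH}, and $\overline X{}'=\Cone(Z)$. Let $X_0,X_1,Y\subseteq X'$ be the subcones on $A_0,A_1,B$. They are convex, since coordinate projections are $1$-Lipschitz retractions onto them. Hence
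$$
X=X_0\cup\big(Y\times[0,1]\big)\cup X_1\cong W\setminus Z
$$
is $\mathrm{CAT}(0)$ \cite[II.11.1]{BH}.

The map $\pi\colon X\to X'$ which collapses the intervals is $1$-Lipschitz, and $X'$ is a $k$-homology manifold by Lemma~\ref{lem:duality}(2). A geodesic in $X'$ meets $Y$ in an interval or not at all. It thus consists of at most three segments, each lying in $X_0$ or $X_1$, so $\pi$ decreases distances by at most $4$. Lemma~\ref{lem:rough} gives $\overline X\sim_Z\Cone(Z)$.

Finally, $\overline X\cong W$ relative to $Z$. In both compactifications, a sequence converges to $z\in Z$ exactly when its image in $\Cone(Z)$ does.
\end{proof}

Recall that a polyhedron is \emph{collapsible} if it can be reduced to a point by elementary collapses \cite[Ch.~3]{RS}.

\begin{thm}\label{thm:collapse}
Let $X$ be a compact $k$-homology manifold and $K\subseteq X$ a collapsible subpolyhedron. Then $\Shv_k(X)\simeq\Shv_k(X/K)$.
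\end{thm}
\begin{proof}
A simplicial complex is \emph{nonevasive} if it is a point, or if it has a vertex whose link and whose deletion are both nonevasive. Nonevasive complexes are contractible, and the barycentric subdivision of a simplicially collapsible complex is nonevasive \cite{welker}. We may therefore triangulate $X$ so that $K$ is a nonevasive full subcomplex.

In the barycentric subdivision of $X$, let $N(K)$ be spanned by the barycenters of the simplices having a vertex in $K$. Let $\dot N(K)$ be spanned by the barycenters of those which also have a vertex outside $K$. Then $N(K)$ is a regular neighborhood of $K$ with frontier $\dot N(K)$, and $N(K)/K\cong\Cone(\dot N(K))$ relative to $\dot N(K)$. By Corollary~\ref{cor:glue}, it suffices to show that
\begin{equation}\label{eq:induct}
N(K)\sim_{\dot N(K)}\Cone(\dot N(K)).
\end{equation}
We prove this for all such pairs $(X,K)$, by induction on the number of vertices of $K$. If $K$ is a point, the two sides are equal.

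Otherwise choose a vertex $v$ whose deletion $K'$ and link $K_v$ are nonevasive. Define three full subcomplexes of the barycentric subdivision, spanned by the barycenters of the simplices that contain
\begin{itemize}
\item $v$ and a vertex of $K'$, for $A$;
\item a vertex of $K'$ and a vertex outside $K$, for $A_0$;
\item $v$ and a vertex outside $K$, for $A_1$.
\end{itemize}
Any two of them intersect in the same subcomplex $B$, and
$$
\dot N(K')=A\cup A_0,\qquad \dot N(v)=A\cup A_1,\qquad \dot N(K)=A_0\cup A_1.
$$
Moreover $N(K)=N(K')\cup_AN(v)$. The pair $(A,B)$ is $(N(K_v),\dot N(K_v))$ formed in the link of $v$ in $X$, which is again a $k$-homology manifold.

Write $Z=\dot N(K)$. Applying \eqref{eq:induct} to $K'$ and gluing, we get
$$
N(K)\sim_Z\Cone(A\cup A_0)\cup_A\Cone(A\cup A_1)=(c_0*A_0)\cup\Sigma A\cup(c_1*A_1).
$$
Here the suspension $\Sigma A$ has poles $c_0,c_1$ and is attached along $\Sigma B$. Applying \eqref{eq:induct} to $K_v$ and suspending gives
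$$
\Sigma A\sim_{\Sigma B}\Sigma\Cone(B)=B*[c_0,c_1].
$$
Thus $N(K)\sim_ZW$, with $W$ as in Lemma~\ref{lem:arc}.

The space $W\setminus Z$ is obtained from the open subset $N(K)\setminus Z$ of $X$ by collapsing first $K'$, and then each of the parallel copies of $K_v$ in $\Sigma A$. It is a $k$-homology manifold by Lemma~\ref{lem:duality}(2). The complex $Z$ is flag, being full in a barycentric subdivision. So Lemma~\ref{lem:arc} completes the induction.
\end{proof}

\section{When do two closed manifolds have the same sheaves?}

We now come to the main results.

\begin{thm}\label{thm:main}
Let $n\geq28$ and $r\geq2$. There are $r$ pairwise non-homeomorphic closed $10$-connected smooth $n$-manifolds $X_1,\dots,X_r$ such that
$$
\Shv(X_1,\mathcal C)\simeq\dots\simeq\Shv(X_r,\mathcal C)
$$
for every presentable stable $\infty$-category $\mathcal C$ on which some prime acts invertibly.
\end{thm}

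\begin{thm}\label{thm:kervaire}
For $n\geq28$ there is a closed PL $n$-manifold $M$, not homeomorphic to any smooth manifold, such that
$$
\Shv(M,\mathcal C)\simeq\Shv(S^{10}\times S^{n-10},\mathcal C)
$$
for every presentable stable $\infty$-category $\mathcal C$ on which $2$ acts invertibly.
\end{thm}

We use simply connected surgery as in \cite{KM,browder}. A \emph{normal map} is a degree one map covered by a stable isomorphism of tangent bundles. Smooth manifolds and embeddings are triangulated where necessary.

\subsection{Singular concordances}

\begin{defn}
A \emph{$k$-concordance} is a compact connected polyhedron $Q$ with a collared subpolyhedron $\partial Q=C\cup H_0\cup H_1\cup F$ such that
\begin{enumerate}[label=(\roman*)]
\item $Q\setminus\partial Q$ is a $k$-homology manifold;
\item the faces $C,H_0,H_1,F$ have compatible product collars, as in a manifold with corners, the first three are PL manifolds, and $H_0\cap H_1=\varnothing$; and
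\item $Q$ collapses onto $F\cup H_0$ and also onto $F\cup H_1$.
\end{enumerate}
\end{defn}

Let $R$ be a compact connected PL manifold of dimension $n=\dim Q+m$, and let $e\colon C\times D^m\to\partial R$ be an embedding. For $\varepsilon=0,1$, choose disjoint collars $H_\varepsilon\times[0,1]\subseteq Q$. Then $e$ restricts to an embedding $e_\varepsilon$ of $(C\cap H_\varepsilon)\times[0,1]\times D^m$. Put
$$
R_\varepsilon=R\cup_{e_\varepsilon}\big(H_\varepsilon\times[0,1]\times D^m\big).
$$

\begin{prop}\label{prop:concordance}
Suppose that $\partial R_0$ and $\partial R_1$ are spheres, and that the closed manifolds $M_\varepsilon=R_\varepsilon\cup D^n$ are orientable. Then $\Shv_k(M_0)\simeq\Shv_k(M_1)$.
\end{prop}
\begin{proof}
Let $\widehat R=R\cup_e(Q\times D^m)$. Its boundary $\partial\widehat R$ is the union of $Q\times\partial D^m$, $(F\cup H_0\cup H_1)\times D^m$ and the closure of $\partial R\setminus e(C\times D^m)$. This boundary is collared, and its complement in $\widehat R$ is a $k$-homology manifold. Hence
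$$
X=\widehat R\cup\Cone(\partial\widehat R)
$$
is a connected $k$-homology manifold away from the cone point.

Let $Q_\varepsilon\cong Q$ be the closure of the complement of the collar on $H_\varepsilon$, and put
$$
K_\varepsilon=(Q_\varepsilon\times D^m)\cup\Cone(\partial\widehat R).
$$
By (iii), $Q_\varepsilon$ collapses onto its intersection with $F\cup H_{1-\varepsilon}$. So $Q_\varepsilon\times D^m$ collapses onto its intersection with $\partial\widehat R$. Thus $K_\varepsilon$ collapses onto a cone, and is collapsible.

The complement $X\setminus K_\varepsilon$ is the interior of $R_\varepsilon$. Taking one-point compactifications gives $X/K_\varepsilon\cong M_\varepsilon$. By Lemma~\ref{lem:duality}(3), $X$ is a $k$-homology manifold at the cone point too. Now apply Theorem~\ref{thm:collapse} to $K_0$ and to $K_1$.
\end{proof}

In checking (iii) we use two standard facts: a cone collapses onto any subcone, and $\Cone(J)$ collapses onto $J$ if $J$ is collapsible.

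\subsection{A partner for a product of spheres}

\begin{proof}[Proof of Theorem~\ref{thm:kervaire}]
Let $k=\Z[1/2]$ and $m=n-11$. Let $\Pi$ be the plumbing of two copies of the tangent disc bundle of $S^5$. Its boundary $\Sigma_K$ is an exotic $9$-sphere \cite{kervaire}.

The boundary connected sum $(S^9\times I)\natural\Pi$ is a cobordism from $S^9$ to $\Sigma_K$ with a normal map to $S^9\times I$. The kernel has a basis $x,y$ with $x\cdot y=1$. The quadratic refinement vanishes on $2x$, so we can do surgery on this class. Since $2x$ spans a Lagrangian over $k$, the resulting normal map $V\to S^9\times I$ is a $k$-homology equivalence. Hence
$$
S=D^{10}\cup V\cup\Cone(\Sigma_K)
$$
is a PL manifold and a $k$-homology sphere. So $Q=\Cone(S)$ is a $k$-concordance with $C=V$, $H_0=D^{10}$, $H_1=\Cone(\Sigma_K)$ and $F=\varnothing$.

Take $R=D^{10}\times S^{m+1}$. By general position, the map $V\to S^9\times I\subseteq\partial R$ is homotopic, relative to a collar of $S^9$, to a smooth embedding. The bundle data give this embedding a normal framing which is standard on the collar. We obtain $e\colon V\times D^m\to\partial R$, and $M_0=S^{10}\times S^{m+1}$.

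Attaching the handle $H_1\times D^{m+1}$ to $S^9\times D^{m+2}$ instead of $R$ gives a contractible manifold with simply connected boundary $\partial R_1$. So $\partial R_1$ is a PL sphere, and Proposition~\ref{prop:concordance} applies.

The manifold $M=M_1$ is $9$-connected. The primary obstruction to smoothing it is a topological invariant \cite{KS}, and lies in
$$
H^{10}(M;\pi_9(\Top/O))\cong H^{10}(R_1,R;\Theta_9)\cong\Theta_9.
$$
It is the obstruction to extending the smoothing of $R$ over the handle $\Cone(\Sigma_K)\times D^{m+1}$, namely $[\Sigma_K]\neq0$.
\end{proof}

\subsection{The smooth manifolds}\label{subsec:smooth}
Fix a power of two $q\geq64$, and put $m=n-14\geq14$. No prime is chosen in this subsection.

Let $\Omega$ be the boundary connected sum of $31q/2$ copies of the $12$-dimensional $E_8$-plumbing. It is stably framed and has signature $124q$. Since $|bP_{12}|=992$ divides $31q/2$, its boundary is diffeomorphic to $S^{11}$ \cite{KM}. The framing on the boundary differs from the standard one by a class $\theta\in\pi_{11}(SO)=\pi_{12}(BO)$. The signature theorem for $\Omega\cup D^{12}$ shows that the Hirzebruch class of $\theta$ is
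\begin{equation}\label{eq:Ltheta}
L_3(\theta)=\pm124q.
\end{equation}

Let $E_1=[0,1]$ and let $E_2$ be a polygon with $2q$ sides. Identify every second side of $E_2$ with $E_1$, preserving the boundary orientation, and call the other sides \emph{free}. Suppose a polyhedron $Y$ contains $q$ disjoint copies of $Y'$. We write
$$
\langle Y,Y'\rangle=(Y\times E_1)\cup(Y'\times E_2),
$$
where the $j$th copy of $Y'\times E_1$ is glued to the product of $Y'$ with the $j$th non-free side. The \emph{free part} of $\langle Y,Y'\rangle$ is the union of $Y\times\partial E_1$ and the products of $Y'$ with the free sides.

Choose $q$ disjoint, coherently oriented discs $D^{11}\subseteq\partial D^{12}$, and let $A$ be the closure of their complement in $\partial D^{12}$. Put
$$
H=\langle D^{12},D^{11}\rangle,\qquad B=\langle A,S^{10}\rangle\subseteq\partial H.
$$
Then $H$ is an orientable $13$-manifold with the homotopy type of a graph. Up to homotopy, it is obtained from the $12$-manifold $B$ by attaching an $11$-cell and then a $12$-cell, with incidence number $q$. Composing $\theta$ with the degree one collapse gives maps
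$$
\theta_A\colon A\to A/\partial A\to S^{11}\to SO(m),\qquad
\theta_B\colon B\to A/\partial A\to S^{11}\to SO(m).
$$

Let $U$ be obtained from $B\times I\times D^{m+1}$ by attaching $2$-handles to $B\times\{0\}\times D^{m+1}$ along a free basis of $\pi_1B\cong\pi_1H$. Let $\Sigma=\partial U$. We have the embedding
$$
f_0\colon B\times D^{m+1}=B\times\{1\}\times D^{m+1}\to\Sigma,
$$
and we let $f_1$ be $f_0$ with its normal framing twisted by $\theta_B$.

For $\varepsilon=0,1$, the manifold $U\cup_{f_\varepsilon}(H\times D^{m+1})$ is contractible and has a spine of dimension at most $13$. Its boundary is therefore simply connected, and it is a smooth disc by the $h$-cobordism theorem. We can thus form smooth manifolds
$$
N_\varepsilon=(\Sigma\times I)\cup_{f_\varepsilon}(H\times D^{m+1})\cup D^n
$$
with $U\cup_\Sigma N_\varepsilon=S^n$. Define
$$
M_\varepsilon(q)=N_0\cup_\Sigma N_\varepsilon.
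$$

As $U$ has a spine of dimension at most $12$, its complement $N_0$ is $14$-connected. The complement of a point in $M_\varepsilon(q)$ is homotopy equivalent to $N_0\cup_BH$. Hence $M_\varepsilon(q)$ is $10$-connected, and $H^{12}(M_\varepsilon(q);\Z)\cong\Z/q$ is generated by the dual of the $12$-cell.

\begin{lem}\label{lem:invariant}
Every closed $10$-connected smooth manifold $M$ carries a class $\ell(M)\in H^{12}(M;\Z_{(2)})$ which is preserved by homeomorphisms and, for $\dim M\geq14$, is additive under connected sums. We have $\ell(M_0(q))=0$, while $\ell(M_1(q))$ is the element of order two in $\Z/q$.
\end{lem}
\begin{proof}
We claim that $L_3\colon\pi_{12}(B\Top)\to\Q$ takes values in $8\Z_{(2)}$. The $J$-homomorphism from $\pi_{12}(BO)$ to $\pi_{12}(BG)=\pi_{11}^s$ is onto. So $\pi_{12}(B\Top)$ is generated by the images of $\pi_{12}(G/\Top)$ and $\pi_{12}(BO)$. On the first group, $L_3$ is up to sign $8$ times the surgery obstruction. On a generator of the second, $p_3=\pm2\cdot5!$, and so
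$$
L_3=\tfrac{62}{945}\,p_3=\pm8\cdot\tfrac{124}{63}.
$$
This proves the claim.

Thus $L_3/8$ defines a class in $H^{12}(B\Top\langle12\rangle;\Z_{(2)})$, where $B\Top\langle12\rangle$ is the $11$-connected cover. The stable tangent map of $M$ lifts to this cover, because $\pi_{11}(BO)=0$. The lift is unique up to homotopy, because $M$ is $10$-connected. We let $\ell(M)$ be the pullback of the class. It depends only on the topological stable tangent bundle, and it is additive.

The manifold $M_0(q)$ is the double of a codimension zero submanifold of $\R^n$. It is therefore stably parallelizable, and $\ell(M_0(q))=0$. Restrict a stable framing to $N_0$ and to $H\times D^{m+1}$. This shows that, away from a point, the stable tangent bundle of $M_1(q)$ is obtained from trivial bundles by clutching along $B$ with $\theta_B^{\pm1}$. It is thus the pullback of $\pm\theta$ along a map to $S^{12}$ which has degree $\pm1$ on the $12$-cell. By \eqref{eq:Ltheta},
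$$
\ell(M_1(q))=\pm31q/2\equiv q/2\pmod q.\qedhere
$$
\end{proof}

\subsection{Proof of the main theorem}
Now fix a prime $p$ and put $k=\Z[1/p]$.

\begin{lem}\label{lem:blocks}
There are compact smooth manifolds $V$ and $T$, the second with corners, and normal maps $v\colon V\to S^{10}\times I$ and $t\colon T\to A\times I$ such that
\begin{enumerate}[label=(\roman*)]
\item $v$ and $t$ are $k$-homology equivalences;
\item $v$ is the identity over $S^{10}\times\partial I$, and $t$ restricts to $v$ over each of the $q$ components of $\partial A\times I$; and
\item $t$ is the identity over $A\times\{0\}$, and over $A\times\{1\}$ it is the identity map covered by the bundle automorphism $\theta_A$.
\end{enumerate}
\end{lem}
\begin{proof}
Consider a maximal order in the rational quaternion algebra ramified at $p$ and $\infty$, with the bilinear form $\operatorname{trd}(x\overline y)$. This is an even positive definite lattice of rank $4$ and determinant $p^2$ \cite[Ch.~15]{voight}. By plumbing, there is a stably framed $5$-connected $12$-manifold $\Pi$ whose intersection form is the negative of $31$ copies of this lattice. It has signature $-124$, and $\partial\Pi$ is a $k$-homology sphere.

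Put $V=(S^{10}\times I)\#\partial\Pi$. Form the boundary connected sum of $A\times I$ with a copy of $\Pi$ along each component of $\partial A\times I$, and with $\Omega$ along $A\times\{1\}$. The collapse maps and the framings give normal maps satisfying (ii) and (iii), and $v$ is a $k$-homology equivalence. The kernel of the map to $A\times I$ is concentrated in degree $6$, where it is the even lattice
$$
\mathcal L=H_6(\Pi)^{\oplus q}\oplus H_6(\Omega).
$$
This lattice has signature zero and becomes unimodular over $k$.

The torsion subgroup of the Witt group $W(\Q)$ is killed by $4$, and the class of a unimodular lattice is a multiple of $\langle1\rangle$ \cite[Ch.~IV]{MH}. Since $4$ divides $q$, the form $\mathcal L\otimes\Q$ is hyperbolic. So $\mathcal L$ has a primitive totally isotropic sublattice $\mathcal L_0$ of half its rank.

A basis of $\mathcal L_0$ is represented by disjoint framed embedded $6$-spheres in the interior. Let $t\colon T\to A\times I$ be the result of surgery on them. Over $k$ the sublattice $\mathcal L_0$ is a Lagrangian in a unimodular form, so the surgeries kill the kernel with coefficients in $k$.
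\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
`The concordance.' Cap off the two ends of $V$ to get a $k$-homology sphere
$$
S=D^{11}_0\cup V\cup D_1^{11}.
$$
The boundary of $T$ consists of two copies of $A$ and $q$ copies of $V$. Attach a copy of $\Cone(S)$ along each copy of $V$. Each copy of $A$ is thereby completed to an $11$-sphere by $q$ discs $D^{11}_\varepsilon$, and we fill in this sphere with a disc $D^{12}_\varepsilon$. The result
$$
\Lambda=T\cup\bigsqcup^q\Cone(S)\cup D_0^{12}\cup D_1^{12}
$$
is a $k$-homology manifold. By Lemma~\ref{lem:blocks}(i) and Mayer--Vietoris, it has the $k$-homology of $\partial(D^{12}\times I)$, so it is a $k$-homology sphere. Put
$$
Q=\langle\Cone(\Lambda),\Cone(S)\rangle,\qquad
C=\langle T,V\rangle,\qquad
H_\varepsilon=\langle D^{12}_\varepsilon,D^{11}_\varepsilon\rangle\cong H,
$$
and let $F$ be the free part of $Q$. The two pieces of $Q$ are products of cones on $k$-homology spheres with discs, and they are glued along collared faces. This gives conditions (i) and (ii) for a $k$-concordance.

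For (iii), note that $\Cone(S)$ collapses onto $D^{11}_\varepsilon$. So the subpolyhedron
$$
J=D_\varepsilon^{12}\cup\bigsqcup^q\Cone(S)\subseteq\Lambda
$$
is collapsible, and $\Cone(\Lambda)$ collapses onto $J$. Now collapse $\Cone(\Lambda)\times E_1$ onto $(J\times E_1)\cup(\Cone(\Lambda)\times\partial E_1)$. Then collapse $\Cone(S)$ onto $D^{11}_\varepsilon$, first over the interior of $E_2$ and then over the interiors of its non-free sides. What remains is $F\cup H_\varepsilon$.

`The embedding.' The maps $t$ and $v$ glue to a normal map $C\to B\times I$. It is the identity over $B\times\{0\}$, and over $B\times\{1\}$ it is the identity covered by $\theta_B$. Compose it with
$$
B\times I\subseteq B\times I\times D^m\cong B\times D^{m+1}\xrightarrow{f_0}\Sigma.
$$
We have $\dim C=13$ and $\dim\Sigma=13+m\geq27$. So the composite is homotopic to a smooth embedding, relative to collars of the two ends.

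The bundle data stably trivialize the normal bundle of this embedding. As $m>\dim C$, they give a normal framing, which is standard at one end and twisted by $\theta_B$ at the other. (The sign of the twist depends only on conventions, and we use the same sign in defining $f_1$.) We obtain an embedding $e\colon C\times D^m\to\Sigma$ such that $e_\varepsilon$ is isotopic to $f_\varepsilon$.

Apply Proposition~\ref{prop:concordance} with $R=N_0\#Y$, where $Y$ is any closed connected oriented smooth $n$-manifold. It gives
\begin{equation}\label{eq:swap}
\Shv_k(M_0(q)\#Y)\simeq\Shv_k(M_1(q)\#Y).
\end{equation}
The manifolds here do not depend on $p$, and \eqref{eq:swap} holds for every $p$.

`The family.' Let $q_i=2^{i+5}$ for $1\leq i\leq r$, and put
$$
X_j=M_1(q_j)\ \#\ \mathop{\#}_{i\neq j}M_0(q_i).
$$
By \eqref{eq:swap}, each $X_j$ is a $\mathcal C$-partner of $\#_iM_0(q_i)$ whenever some prime acts invertibly on $\mathcal C$. By Lemma~\ref{lem:invariant}, the class $\ell(X_j)\in\bigoplus_i\Z/q_i$ is divisible by $q_j/2$ but not by $q_j$. So no two of the $X_j$ are homeomorphic.
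\end{proof}

\begin{rmk}
The manifolds $X_j$ are homotopy equivalent, since Proposition~\ref{prop:concordance} connects them by collapsing contractible subpolyhedra. They are partners over $\Z[1/2]$ and over $\Z[1/3]$, hence locally on $\operatorname{Spec}\Z$. However, the singular space joining them depends on the prime, and we do not claim that the equivalences glue. Lemma~\ref{lem:blocks} uses an even lattice whose signature is $4$ modulo $8$, and no such lattice is unimodular over $\Z$.
\end{rmk}

\appendix
\section{Descent for closed subspaces}

We record the standard descent statement used in the proof of Theorem~\ref{thm:collapse}.

\begin{prop}\label{prop:descent}
Let $Z\subseteq W$ be a closed subspace of a compact space, and let $f\colon Z\to Y$ be a map to a compact space. Then pullback induces an equivalence
$$
\Shv_k(W\cup_ZY)\simeq\Shv_k(W)\times_{\Shv_k(Z)}\Shv_k(Y).
$$
\end{prop}
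\begin{proof}
Let $G\colon\Shv_k(W\setminus Z)\to\Shv_k(Z)$ be the gluing functor for $W$. By proper base change, the gluing functor for the decomposition of $W\cup_ZY$ into $W\setminus Z$ and $Y$ is $f_*G$. So the left side is the $\infty$-category of triples $(\mathscr F,\mathscr E,\mathscr E\to f_*G\mathscr F)$. The right side is the $\infty$-category of triples $(\mathscr F,\mathscr E,f^*\mathscr E\to G\mathscr F)$. The two agree by adjunction.
\end{proof}

\begin{cor}\label{cor:glue}
Suppose $W\sim_ZW'$. Then $W\cup_ZY\sim_YW'\cup_ZY$ for every map $Z\to Y$ to a compact space, and $\Sigma W\sim_{\Sigma Z}\Sigma W'$.
\end{cor}
\begin{proof}
The first claim follows from Proposition~\ref{prop:descent}. For the second, the same proposition and the K\"unneth formula give
$$
\Shv_k(\Sigma W)\simeq\big(\Shv_k(W)\otimes\Shv_k([0,1])\big)\times_{\Shv_k(W)^{\times2}}\Shv_k(\pt)^{\times2}.
$$
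The right side is functorial in $\Shv_k(W)$ as an object under $\Shv_k(\pt)$. Applied to $\Shv_k(\pt)\to\Shv_k(W)\to\Shv_k(Z)$, it gives the pullback functors
$$
\Shv_k([0,1])\to\Shv_k(\Sigma W)\to\Shv_k(\Sigma Z).
$$
Precomposing with $\Shv_k(\pt)\to\Shv_k([0,1])$ proves the claim.
\end{proof}

\begin{thebibliography}{Wel99}

\bibitem[AG97]{ancel-guilbault}
F.~D. Ancel and C.~R. Guilbault.
Interiors of compact contractible $n$-manifolds are hyperbolic ($n\geq5$).
{\em J. Differential Geom.}, 45, 1997.

\bibitem[And80]{anderson}
G.~A. Anderson.
$\Lambda$-homology cobordism bundles.
{\em Pacific J. Math.}, 87(2), 1980.

\bibitem[Aok24]{aoki}
K.~Aoki.
The smashing spectrum of sheaves.
Preprint, 2024.

\bibitem[BH99]{BH}
M.~R. Bridson and A.~Haefliger.
{\em Metric Spaces of Non-Positive Curvature}.
Springer, 1999.

\bibitem[Bre97]{bredon}
G.~E. Bredon.
{\em Sheaf Theory}.
Second edition, Springer, 1997.

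\bibitem[Bro72]{browder}
W.~Browder.
{\em Surgery on Simply-Connected Manifolds}.
Springer, 1972.

\bibitem[DJ91]{davis-januszkiewicz}
M.~W. Davis and T.~Januszkiewicz.
Hyperbolization of polyhedra.
{\em J. Differential Geom.}, 34, 1991.

\bibitem[Efi24]{efimov}
A.~I. Efimov.
$K$-theory and localizing invariants of large categories.
Preprint arXiv:2405.12169, 2024.

\bibitem[Gao17]{gao}
H.~Gao.
Radon transform for sheaves.
Preprint arXiv:1712.06453, 2017.

\bibitem[Har23]{harr-compact}
O.~Harr.
Compact sheaves on a locally compact space.
Preprint arXiv:2309.12127, 2023.

\bibitem[Har26]{harr-reconstruction}
O.~Harr.
Reconstruction of graphs and surfaces from derived categories.
Preprint arXiv:2610.13488, 2026.

\bibitem[Ker60]{kervaire}
M.~A. Kervaire.
A manifold which does not admit any differentiable structure.
{\em Comment. Math. Helv.}, 34:257--270, 1960.

\bibitem[KM63]{KM}
M.~A. Kervaire and J.~W. Milnor.
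Groups of homotopy spheres: I.
{\em Ann. of Math.}, 77:504--537, 1963.

\bibitem[KS77]{KS}
R.~C. Kirby and L.~C. Siebenmann.
{\em Foundational Essays on Topological Manifolds, Smoothings, and Triangulations}.
Princeton University Press, 1977.

\bibitem[Lur09]{HTT}
J.~Lurie.
{\em Higher Topos Theory}.
Princeton University Press, 2009.

\bibitem[Lur17]{HA}
J.~Lurie.
{\em Higher Algebra}.
2017.

\bibitem[MH73]{MH}
J.~Milnor and D.~Husemoller.
{\em Symmetric Bilinear Forms}.
Springer, 1973.

\bibitem[Nee01]{neeman}
A.~Neeman.
On the derived category of sheaves on a manifold.
{\em Doc. Math.}, 6:483--488, 2001.

\bibitem[PS20]{petit-schapira}
F.~Petit and P.~Schapira.
Thickening of the diagonal and interleaving distance.
Preprint arXiv:2006.13150, 2020.

\bibitem[Qui75]{quinn}
F.~Quinn.
Semifree group actions and surgery on PL homology manifolds.
In {\em Geometric Topology}, Lecture Notes in Math. 438. Springer, 1975.

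\bibitem[RS72]{RS}
C.~P. Rourke and B.~J. Sanderson.
{\em Introduction to Piecewise-Linear Topology}.
Springer, 1972.

\bibitem[Sch95]{schapira}
P.~Schapira.
Tomography of constructible functions.
In {\em Applied Algebra, Algebraic Algorithms and Error-Correcting Codes}, Lecture Notes in Comput. Sci. 948. Springer, 1995.

\bibitem[Voi21]{voight}
J.~Voight.
{\em Quaternion Algebras}.
Springer, 2021.

\bibitem[Vol23]{volpe}
M.~Volpe.
The six operations in topology.
Preprint arXiv:2110.10212, 2023.

\bibitem[Wel99]{welker}
V.~Welker.
Constructions preserving evasiveness and collapsibility.
{\em Discrete Math.}, 207:243--255, 1999.

\end{thebibliography}

\end{document}
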